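\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\eb}{\overline{e}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cd}{cd}
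\DeclareMathOperator{\GW}{GW}

\title{$H$-space structures on motivic spheres and the motivic Hopf invariant one problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the unstable motivic Hopf invariant one problem over every field of characteristic not $2$, and determine exactly which motivic spheres are $H$-spaces. Balderrama--Culver--Quigley reduced both questions to four spheres. We show that each of the four is an $H$-space precisely when the base field satisfies an explicit arithmetic condition.

We then turn to the $1$-line of the motivic Adams spectral sequence, where we show that the classes left undecided over finite fields are governed by the strong Kervaire invariant problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Adams \cite{Ada60}, the sphere $S^n$ carries a unital product only for $n\in\{0,1,3,7\}$. Motivic spheres $S^{n,b}=\Sigma^{n-b}\G_m^{\wedge b}$ have a weight as well as a dimension, and they live over a base field $F$. The motivic form of the question may depend on both.

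Seven motivic spheres are $H$-spaces over every field. Four are the classical ones, placed in weight zero. The other three are $S^{1,1}$, $S^{3,2}$ and $S^{7,4}$, whose products come from split composition algebras \cite{DI13}. Balderrama--Culver--Quigley \cite[\S6]{BCQ21} proved that the only further candidates are
\[
S^{3,1},\qquad S^{7,1},\qquad S^{7,2},\qquad S^{7,3},
\]
and ruled these out over $\R$. They left open whether any of the four is an $H$-space over any field. Our main theorem completes the classification.

\begin{thmx}[Section \ref{sec:hopf}]\label{thmx:main}
Let $F$ be a field of characteristic not $2$, and let $n\geq b\geq 0$. The following are equivalent.
\begin{enumerate}
\item $S^{n,b}$ admits an $H$-space structure over $F$.
\item There is a map $S^{2n+1,2b}\to S^{n+1,b}$ of Hopf invariant one over $F$.
\item $S^{n,b}$ occurs in the following table, and $F$ satisfies the condition beside it.
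\end{enumerate}
\begin{center}
\begin{tabular}{ll}
\toprule
Sphere & Condition on $F$\\
\midrule
$S^{0,0}$, $S^{1,0}$, $S^{3,0}$, $S^{7,0}$ & none\\
$S^{1,1}$, $S^{3,2}$, $S^{7,4}$ & none\\
$S^{3,1}$ & $F$ contains a primitive $8$th root of unity\\
$S^{7,1}$, $S^{7,3}$ & $F$ contains a primitive $16$th root of unity\\
$S^{7,2}$ & $2$ is a square and $-1$ is a sum of two squares\\
\bottomrule
\end{tabular}
\end{center}
\end{thmx}

\begin{remark}
No localization or completion is involved in this statement. Over $\mathbb{C}$ there are exactly eleven motivic spheres which are $H$-spaces, and $\Sigma\PP^1=S^{3,1}$ is one of them. Over $\F_q$, the last three rows read $q\equiv1\pmod 8$, $q\equiv 1\pmod{16}$, and $q\equiv\pm1\pmod 8$.
\end{remark}

\subsection{Brief overview}

The conditions in Theorem \ref{thmx:main} are necessary for stable reasons. The work lies in showing that they suffice. Classically, the Whitehead square on $S^n$ vanishes once the top cell of $\RP^n$ splits off stably, an idea going back to James \cite{Jam76}. We follow this idea in three steps.

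First, we build in Section \ref{sec:proj} a motivic model $P^n$ of $\RP^n$ which is partly algebraic and partly simplicial. Its top cell is $S^{n,b}$, all of its cells have positive weight, and its Kahn--Priddy map exists after only $b$ Tate suspensions. Second, we split off the top cell of $P^n$ by \'etale obstruction theory over a ring of $2$-integers, or over a conic on such a ring. Third, we desuspend this splitting in Section \ref{sec:hopf}. Because the cells of $P^n$ have positive weight, the last step is unobstructed over fields of cohomological dimension at most $2$. The sphere $S^{7,2}$ also requires one field of dimension $3$. There a further obstruction appears, which we remove with the Adem relations and Kato's Hasse principle.

\subsection{Summary of further results}

The stable Hopf invariant one problem asks for the permanent cycles on the $1$-line of the motivic Adams spectral sequence. In \cite[\S7]{BCQ21} the differentials $d_2(h_{a+1})=(h_0+\rho h_1)h_a^2$ are established over every field. Over $\F_q$, the only classes left undecided there are $\rho\tau^{2m}h_a$ for $a\geq4$ and $q\equiv 3\pmod 4$. They are the case $d=1$ of the following.

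\begin{thmx}[Section \ref{sec:1line}]\label{thmx:kervaire}
Let $F$ be a perfect field with $\cd_2F\leq d$, where $d\in\{1,2\}$, and let $\omega\in K^M_d(F)/2$ be a nonzero multiple of $\rho$. Fix $a\geq 4$ and $m\geq0$.
\begin{enumerate}
\item If the classical $(2^a-2)$-stem has an element of Kervaire invariant one and order $2$, then $\omega\tau^{2m}h_a$ is a permanent cycle. For $d=1$ the converse holds.
\item If $\omega\tau^{2m}h_a$ is a permanent cycle, then the classical $(2^a-2)$-stem has an element of Kervaire invariant one.
\end{enumerate}
In particular, $\omega\tau^{2m}h_a$ is a permanent cycle for $a\leq6$, and is not for $a\geq8$.
\end{thmx}

\subsection{Earlier work}

Besides \cite{BCQ21}, our main input is the $\PP^1$-Freudenthal theorem of Asok--Bachmann--Hopkins \cite{ABH23}. Gant--Williams \cite{GW25} used that theorem to compare unstable motivic and classical homotopy groups of spheres over algebraically closed fields of characteristic zero. Their comparison takes place in the stable range, which does not contain the Whitehead squares. Roots of unity were used to shift the weight of unstable maps by Asok--Fasel--Hopkins \cite{AFH20}; see also \cite{FH26}. The idea of constructing motivic classes \'etale locally over bases of small cohomological dimension is prominent in \cite{BO21,BBX25}. In characteristic zero there is an equivalence $S^{3,1}\simeq\Omega^{1,1}\mathrm{HP}^\infty$ \cite{ABH22}, but a $\G_m$-loop space need not have a product.

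\subsection{Future directions}

Theorem \ref{thmx:main} is complete in characteristic not $2$, and we say nothing about characteristic $2$. The stable problem is not finished here. Over finite fields, Theorem \ref{thmx:kervaire} reduces it to the case $a=7$, which asks whether the class $\theta_6$ of \cite{LWX24} can be chosen of order $2$. We do not decide this. Over $\Q_p$ and $\Q$ we treat some, but not all, of the classes left open in \cite{BCQ21}.

\subsection{Conventions}

\begin{enumerate}
\item Fields have characteristic not $2$. We write $\cd$ for $2$-cohomological dimension and $\chi$ for the $2$-adic cyclotomic character.
\item Stable categories are localized at $2$. We write $\sigma^\infty\colon\SH^{S^1}(F)\rightleftarrows\SH(F):\omega^\infty$ for $\G_m$-stabilization, and omit $\Sigma^\infty$ from the notation.
\item We write $f_q$ and $s_q$ for effective covers and slices. ``Bounded below'' refers to the homotopy $t$-structure.
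\item $H$ is the mod $2$ motivic Eilenberg--MacLane spectrum, and $\M=(K^M_\ast(F)/2)[\tau]$ is the cohomology of a point. The Adem relations are those of \cite[\S2.2]{BCQ21}.
\item Homotopy groups of real projective spaces are stable and $2$-complete.
\item A pair $(n,b)$ is \emph{exceptional} if it is $(3,1)$, $(7,1)$, $(7,2)$ or $(7,3)$.
\end{enumerate}

\section{Some homotopical preliminaries}

This section collects three tools. We compare motivic with \'etale homotopy groups in \S\ref{ssec:etale}, and $S^1$-stable with $\PP^1$-stable homotopy groups in \S\ref{ssec:desusp}. In \S\ref{ssec:whitehead} we reduce the construction of a product to an $S^1$-stable problem.

\subsection{\'Etale realization}\label{ssec:etale}

Let $S$ be a $\Z[\frac12]$-scheme. By rigidity (\cite[Theorem 6.6]{Bac21}, \cite[Theorem 3.1]{BH21}), the $2$-complete \'etale localizations of $\SH^{S^1}(S)$ and $\SH(S)$ both agree with $2$-complete hypersheaves of spectra on the small \'etale site of $S$. Write $r$ for the resulting realization functors. They are symmetric monoidal, preserve colimits, commute with base change, and satisfy $r\sigma^\infty=r$.

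The sheaf $rS^{a,b}$ has stalk $S^a$, with Galois group acting on its homology through $\chi^b$. The sheaf $rH$ is constant with value $H\F_2$. Over an algebraically closed field, $r$ sets $\tau=1$ and takes motivic Steenrod squares to classical ones. Over $\mathbb{C}$ it is completed Betti realization.

Let $LY$ be the $2$-complete \'etale localization of a motivic spectrum $Y$, so that $\pi_{s,w}LY=\pi_0\Gamma(S,r\Sigma^{-s,-w}Y)$. Let $\Phi Y$ be the fiber of $Y^\wedge_2\to LY$. Over a field, for a finite abelian $2$-group $A$, the Beilinson--Lichtenbaum theorem \cite{Voe11} gives
\begin{equation}\label{eq:BL}
\pi_{s,w}\Phi(\Sigma^{m,j}HA)=\begin{cases}H^p_{\text{\'et}}(F,A(j-w))&\text{if } p=m-s-1>j-w,\\0&\text{otherwise.}\end{cases}
\end{equation}
The next lemma is standard in spirit; compare \cite{BEO20,BBX25}.

\begin{lemma}\label{lem:BL}
Let $F$ be perfect with $\cd F\leq d$. If $Y\in\SH(F)$ is bounded below and $(w+d)$-effective, then $\pi_{\ast,w}\Phi Y=0$.
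\end{lemma}
\begin{proof}
We may work mod $2$. First consider $(w+d)$-effective motives. As $\cd F$ is finite, $\Phi(-)/2$ preserves colimits. So it suffices to treat the generators $M(V)(w+d)$ with $V$ smooth and projective \cite{Bon11}. By duality, we are comparing the motivic and \'etale cohomology of $V$ in weight $\dim V+d$. These agree by Beilinson--Lichtenbaum, as the function fields of $V$ have cohomological dimension at most $\dim V+d$.

Slices are motives, so in general $\pi_{\ast,w}\Phi(Y/2)\cong\pi_{\ast,w}\Phi(f_jY/2)$ for all $j$. The connectivity of $rf_jY$ tends to infinity with $j$. Hence, for fixed $s$, the tower $\pi_{s,w}(f_jY/2)$ is eventually constant with value $\pi_{s,w}\Phi(Y/2)$. Since $\rho$ is nilpotent over $F$, the slice filtration on the homotopy groups of each $f_jY/2$ is separated \cite[Theorem 1.1]{BEO20}. So this value is zero.
\end{proof}

\begin{lemma}\label{lem:sphere}
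Let $F$ be perfect with $\cd F\leq d$. If $s\geq0$ and $s-2w\geq d-3$, then $\pi_{s,w}\Phi S^{0,0}=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:BL} it suffices to check this on slices. The zero slice $H\Z$ contributes nothing for $s\geq0$. For $j\geq1$, the slice $s_jS^{0,0}$ is a sum of spectra $\Sigma^{m,j}HA$ with $A$ finite and $m\leq2j-1$ \cite[\S2]{RSO19}. By \eqref{eq:BL}, a contribution requires $j-w+1\leq p\leq d$ for $p=m-s-1$. Then
\[
p\leq 2j-s-2\leq 2(p+w-1)-s-2,
\]
so $p\geq s-2w+4>d$, a contradiction.
\end{proof}

\subsection{Tate desuspension}\label{ssec:desusp}

For $E\in\SH^{S^1}(F)$, let $C(E)$ be the cofiber of $E\to\omega^\infty\sigma^\infty E$. A class $x\in\pi_{s,w}\sigma^\infty E$ lifts to $\pi_{s,w}E$ exactly when its image
\[
o(x)\in\pi_{s,w}C(E)
\]
vanishes.

Let $F$ be perfect. Let $\mathcal{C}(p,q)\subset\SH^{S^1}(F)$ be generated under colimits and extensions by the objects $\Sigma^{p,q}V_+$ with $V$ smooth. Its objects are $(p-q)$-connective. Every bounded below $q$-effective object lies in some $\mathcal{C}(p,q)$ \cite[\S6]{BY20}, and $\omega^\infty$ commutes with $f_q$ for $q\geq0$ \cite{Lev08}.

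We use the following from \cite[Theorem 1, Remark 2, Proposition 4.2.1]{ABH23}, valid after inverting the exponential characteristic. If a space $X$ is weakly $S^{p,q}$-cellular with $p-q\geq2$ and $q\geq2$, then the fiber of $X\to\Omega^{2,1}\Sigma^{2,1}X$ is weakly $S^{a,2q}$-cellular for $a=\min(2p-1,p+2q-1)$. Moreover, $\Omega^{2,1}$ lowers weak cellularity by at most $(2,1)$. Iterating and passing to $S^1$-spectra gives
\begin{equation}\label{eq:ABH}
E\in\mathcal{C}(p,q),\ q\geq2\quad\Longrightarrow\quad C(E)\in\mathcal{C}(p+2q,2q).
\end{equation}

\begin{lemma}\label{lem:counit}
If $Y\in\SH(F)$ is effective and bounded below, then the counit $\sigma^\infty\omega^\infty Y\to Y$ is an $r$-equivalence.
\end{lemma}
\begin{proof}
We may suppose that $F$ is algebraically closed and replace $Y$ by $Y/2$. The values of such a torsion spectrum on the henselization of a smooth variety at a closed point agree with its values on the point \cite{AD18}. So $\omega^\infty Y$ is \'etale locally equivalent to the constant sheaf on $\Gamma(F,\omega^\infty Y)$, and $r\omega^\infty Y\simeq\Gamma(F,\omega^\infty Y)$. The map from this spectrum to $rY$ is an equivalence by Lemma \ref{lem:BL} with $d=w=0$.
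\end{proof}

\begin{proposition}\label{prop:desusp}
Let $F$ be perfect with $\cd F\leq d$, and let $E\in\SH^{S^1}(F)$ be bounded below and $q$-effective with $q\geq2$. Then $\pi_{\ast,w}C(E)$ is a rational vector space for $0\leq w\leq2q-d$.
\end{proposition}
\begin{proof}
Put $C^1=C(E)$ and $C^{j+1}=C(C^j)$. Each $C^j$ is $2q$-effective by \eqref{eq:ABH}, and $rC^j=0$ by Lemma \ref{lem:counit}. Lemma \ref{lem:BL} therefore gives $\pi_{\ast,w}(\sigma^\infty C^j/2)=0$. It follows that
\[
\pi_{s,w}(C^1/2)\cong\pi_{s+j,w}(C^{j+1}/2)
\]
for all $j$. By \eqref{eq:ABH} the connectivity of $C^j$ grows by at least $4$ at each step, so these groups vanish.
\end{proof}

\subsection{Whitehead squares}\label{ssec:whitehead}

Let $(n,b)$ be exceptional, and put $c=\frac{n+1}2-b$. Say that a stable class of degree $(n,b)$ has \emph{odd Hopf invariant} if its geometric realization is a classical element of Hopf invariant one. Equivalently, $\Sq^{n+1}\iota=\tau^cz$ in its cofiber, where $\iota$ and $z$ are the classes of the two cells.

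A map $g\colon S^{2n+1,2b}\to S^{n+1,b}$ has Hopf invariant one if $\iota^2=z$ in its cofiber. Instability \cite{Voe03} gives $\Sq^{n+1}(\tau^c\iota)=\tau^{2c}\iota^2$. So this holds exactly when the stable class of $g$ has odd Hopf invariant; compare \cite[\S6.3]{BCQ21}.

\begin{proposition}\label{prop:whitehead}
Let $F$ be perfect and not formally real, and let $(n,b)$ be exceptional. If some $S^1$-stable map $S^{n+2b,2b}\to S^{2b,b}$ has odd Hopf invariant, then $X=S^{n,b}$ is an $H$-space.
\end{proposition}
\begin{proof}
After multiplying by an odd integer, we may assume the map is integral. The space $\Sigma X$ is $(n-b)$-connected. By Morel's simplicial suspension theorem \cite{Mor12}, our map therefore desuspends to $g\colon S^{2n+1,2b}\to\Sigma X$, and $g$ has Hopf invariant one.

As $n-b\geq2$, there is an exact sequence
\[
\pi_{2n+1,2b}(\Sigma X)\xrightarrow{\ \mathsf{H}\ }\pi_{2n+1,2b}(\Sigma X\wedge X)=\GW(F)\xrightarrow{\ \mathsf{P}\ }\pi_{2n-1,2b}(X)
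\]
in which $\mathsf{P}(1)$ is the Whitehead square of $X$ \cite[Theorems 3.2.1, 4.2.1]{AWW17}. The image of $\mathsf{H}$ is an ideal. As $n+1$ is even, $\mathsf{H}$ sends the Whitehead square of $\Sigma X$ to an element of rank $\pm2$ \cite[Theorem 4.4.1]{AWW17}.

We claim that $\mathsf{H}(g)$ has odd rank. To see this, pass to $\overline{F}$ and argue as in \cite{BS67}. The reduced diagonal of a suspension is canonically null. So a map $h\colon\Sigma Z\to\Sigma X$ yields two nullhomotopies of $(h^\ast\iota)^2$. Their difference is a class $\gamma(h)\in H^{2n,2b}(Z)$, natural in $Z$. The class $\gamma(g)$ is the coefficient of $z$ in $\iota^2$, and so is nonzero. By naturality, the adjoint $S^{2n,2b}\to\Omega\Sigma X$ of $g$ is nonzero on $H^{2n,2b}$. By the James splitting, $H^{2n,2b}(\Omega\Sigma X)$ is generated by the class pulled back along the James--Hopf map. This proves the claim.

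Thus the image of $\mathsf{H}$ contains an element of rank $1$. This is a unit, since the augmentation ideal of $\GW(F)$ is nil when $F$ is not formally real. So $\mathsf{P}(1)=0$. As $X\times X$ is the cofiber of the Whitehead product $S^{2n-1,2b}\to X\vee X$, the fold map extends over $X\times X$.
\end{proof}

\section{Mixed projective spaces}\label{sec:proj}

We now construct the spaces $P^m$, equip them with a transfer map, and split off the top cell of $P^n$. The weight $b\geq1$ is fixed throughout.

\subsection{Cells}

Let $C_2$ act by $-1$ on $U=\A^b\setminus\{0\}$ and on the simplicial sphere $S^{k-1}$. Write $\Ub$ for the quotient scheme $U/C_2$.

\begin{definition}
For $m=2b-1+k$ with $0\leq k\leq\infty$, let $P^m$ be the pushout of motivic spaces over $\Z[\frac12]$
\[
\Ub\longleftarrow(U\times S^{k-1})_{hC_2}\longrightarrow\RP^{k-1}.
\]
Here the homotopy orbits are formed in motivic spaces, and $\RP^{k-1}$ is constant.
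\end{definition}

The Betti realization of $P^m$ is $\RP^m$. Since $U_{hC_2}\to\Ub$ is an \'etale local equivalence, $rP^\infty$ is the constant sheaf $\RP^\infty$.

The sphere $S^k$ is obtained from $S^{k-1}$ by attaching one free cell, and the join $U\ast S^{k-1}$ is $S^{m,b}$. This gives cofiber sequences
\[
S^{m,b}\xrightarrow{\ \phi_m\ }P^m\longrightarrow P^{m+1}.
\]
The scheme $\Ub$ is the complement of the zero section in $\OO(-2)\to\PP^{b-1}$, so it is stably the fiber of $\PP^{b-1}\to\mathrm{Th}(\OO(-2))$. Hence, as an $S^1$-spectrum, $P^m$ has one cell in each dimension $1\leq i\leq m$, of bidegree
\begin{equation}\label{eq:cells}
(i,\ \min(\lceil i/2\rceil,b)).
\end{equation}
In particular, $P^m$ is $1$-effective.

\begin{lemma}\label{lem:torsion}
If $F$ is not formally real and $m\geq 2b$ is even, then $\sigma^\infty P^m$ is killed by a power of $2$.
\end{lemma}
\begin{proof}
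By compactness it suffices to show that $P^m$ is rationally trivial. Over $F$, rational motivic spectra are rational motives \cite{CD19}. The action of $C_2$ on the motive of $U$ is trivial, so $\phi_{2b-1}\colon U\to\Ub$ is a rational equivalence. Inductively, $\phi_m$ is a rational equivalence for every odd $m$, because it has degree $2$ on the top cell.
\end{proof}

\subsection{The transfer}

Write $T=S^{2b,b}=\PP^b/\PP^{b-1}$.

\begin{proposition}\label{prop:transfer}
There is an $S^1$-stable map $\lambda\colon T\wedge P^\infty_+\to T$ whose restriction to $T\wedge BC_{2+}$ is the smash product of $T$ with the classical transfer $BC_{2+}\to S^0$.
\end{proposition}
\begin{proof}
Embed $U$ in $\Ub\times\A^b$ by $u\mapsto(\pm u,u)$. The image is finite \'etale over $\Ub$, and so has canonically trivial normal bundle. Pontryagin--Thom collapse and purity give a map
\[
\lambda'\colon T\wedge\Ub_+\to T\wedge U_+\to T.
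\]
It suffices to show that $\lambda'$ and the classical transfer agree on $T\wedge(U_{hC_2})_+$.

Pull the collapse back along $U\to\Ub$, and use the equivariant map $U\times_{\Ub}U\to C_2$ which records the sign. This exhibits the restriction of $\lambda'$ as induced by a $C_2$-equivariant map $T\wedge U_+\to T\wedge C_{2+}$ followed by the fold map. The restriction of the classical transfer has the same form, with equivariant map given by projecting to $T$ and applying the stable diagonal.

Stably, $T\wedge C_{2+}$ is coinduced. So these equivariant maps are determined by their first components $T\wedge U_+\to T$. These components are the collapses onto the sections $u\mapsto u$ and $u\mapsto0$ of $U\times\A^b$. The sections $u\mapsto su$, for $s\in\A^1$, give a homotopy between them.
\end{proof}

The reduced part of $\lambda$ realizes to the Kahn--Priddy map $\RP^\infty\to S^0$. In the cofiber of that map, $\Sq^{i+1}$ is nonzero on the bottom class for all $i\geq1$ \cite{KP72}. Therefore, for exceptional $(n,b)$:
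\begin{equation}\label{eq:KP}
\text{if $x\in\pi_{n,b}\sigma^\infty P^n$ has degree $1$ on the top cell, $\lambda x$ has odd Hopf invariant.}
\end{equation}

\subsection{Splitting the top cell}

Let $(n,b)$ be exceptional. Put $\OO_0=\Z[\frac12,\sqrt2]$ and
\[
S=\begin{cases}\Spec\Z[\tfrac12,\zeta_{2n+2}]&\text{if $b$ is odd},\\
\Spec\OO_0[u_1,u_2]/(u_1^2+u_2^2+1)&\text{if $b=2$}.\end{cases}
\]
A field satisfies the condition of Theorem \ref{thmx:main} for $S^{n,b}$ exactly when $S$ has a point over it.

\begin{lemma}\label{lem:base}
If $b$ is odd, then $H^i(S,\F_2)=0$ for $i\geq2$. If $b=2$, then $H^i(S,\F_2)=0$ for $i\geq3$, and $\rho^2=0$ on $S$.
\end{lemma}
\begin{proof}
The fields $\Q(\zeta_8)$, $\Q(\zeta_{16})$ and $\Q(\sqrt2)$ have class number one and a single prime above $2$. For the first two, the claim follows from the Kummer sequence and class field theory. For the third, the same tools show that restriction to the two real places,
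\begin{equation}\label{eq:real}
H^i(\OO_0,\F_2)\to H^i(\R,\F_2)^2,
\end{equation}
is bijective for $i\geq2$. It is surjective for $i=1$, as the units $-1$ and $\sqrt2$ have independent signs.

For $b=2$, the map $S\to\Spec\OO_0$ is a form of $\G_m$, so there is a Gysin sequence with an Euler class in $H^2(\OO_0,\F_2)$. This class is nonzero at both real places, where the conic has the \'etale homotopy type of a circle. So it equals $\rho^2$, which therefore dies on $S$. By \eqref{eq:real}, multiplication by $\rho^2$ on $H^i(\OO_0,\F_2)$ is surjective for $i\geq1$ and injective for $i\geq2$. The vanishing follows.
\end{proof}

We shall use the following groups \cite{Liu63}:
\[
\pi_3\RP^\infty=\Z/8,\qquad\pi_7\RP^\infty=\Z/16\oplus\Z/2,\qquad\pi_8\RP^\infty=(\Z/2)^3.
\]

\begin{lemma}\label{lem:pi8}
The map $\pi_8\RP^6\to\pi_8\RP^\infty\oplus\pi_8S^6$, given by inclusion and by pinching onto the top cell, is injective.
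\end{lemma}
\begin{proof}
The kernel of the first component is the image of $\pi_9(\RP^\infty/\RP^6)$. The Atiyah--Hirzebruch spectral sequence for this group has generators $1[9]$, $\eta[8]$ and $\eta^2[7]$. Since $\Sq^2$ is nonzero on $H^7\RP^\infty$, the first supports a differential and the last is hit. Since $\Sq^2$ is nonzero on $H^6\RP^\infty$, a class detected by $\eta[8]$ maps to $\eta^2\in\pi_8S^6$.
\end{proof}

\begin{proposition}\label{prop:etalesplit}
The map $r\phi_{n-1}$ is null over $S$.
\end{proposition}
\begin{proof}
Let $\mathcal{N}$ be the \'etale sheaf on $\Z[\frac12]$ of nullhomotopies of $r\phi_{n-1}$. Its stalk is the space of stable maps $S^n\to\RP^n$ of degree $1$ on the top cell. This is nonempty, as $\RP^3$ and $\RP^7$ are parallelizable. So $\mathcal{N}$ is a torsor under $\Omega^\infty r\Sigma^{-n,-b}P^{n-1}$.

The homotopy sheaves of the latter are locally constant with finite stalks $\pi_{n+i}\RP^{n-1}$. The Galois group acts on the homotopy of each cell through $\chi$, whose image is a pro-$2$ group. Hence these sheaves are iterated extensions of the constant sheaf $\F_2$.

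We first compute the Galois action on $\pi_0\mathcal{N}$. The kernel of $\pi_n\RP^n\to\pi_n\RP^\infty$ is generated by $\phi_n$, which has degree $2$. So an element of $\pi_n\RP^n$ is determined by its degree and its image in $\pi_n\RP^\infty$. A Galois element $g$ preserves the degree. Since $rP^\infty$ is constant, $g$ multiplies the image by $\chi(g)^{-b}$. Thus, for $x\in\pi_0\mathcal{N}$,
\begin{equation}\label{eq:action}
gx=x+\tfrac12(\chi(g)^{-b}-1)\cdot(2x-\phi_n),\qquad 2x-\phi_n\in\pi_n\RP^{n-1}.
\end{equation}
Moreover, $gx=x$ whenever $\chi(g)^b\equiv1\pmod{2n+2}$, since $2n+2$ kills $\pi_n\RP^\infty$. So $\pi_0\mathcal{N}$ is constant over $S$, and for $b=2$ it is already constant over $\OO_0$.

Choose a component $x$. The obstructions to a section of it lie in $H^{i+1}(S,\pi_i\mathcal{N})$ for $i\geq1$. By Lemma \ref{lem:base} they all vanish if $b$ is odd.

If $b=2$, only the first obstruction remains. It is pulled back from a class $\kappa(x)\in H^2(\OO_0,\Pi)$, where $\Pi=\pi_1\mathcal{N}$ has stalk $\pi_8\RP^6$. The injection of Lemma \ref{lem:pi8} is Galois equivariant. The action on its target is by odd scalars, and the target has exponent $2$. So $\Pi$ is a constant sheaf of $\F_2$-vector spaces over $\Z[\frac12]$.

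For $y\in\pi_7\RP^6$, the difference $\kappa(x+y)-\kappa(x)$ is the descent differential $d_2(y)$, which is additive in $y$. As $\chi^2\equiv1\pmod8$, formula \eqref{eq:action} shows that $gx-x\in4\pi_7\RP^6$ for every Galois element $g$ over $\Z[\frac12]$. Hence $\kappa(gx)=\kappa(x)$.

Since $\mathcal{N}$ is defined over $\Z[\frac12]$, it follows that $\kappa(x)\in H^2(\OO_0,\F_2)\otimes\Pi$ is invariant under $\sqrt2\mapsto-\sqrt2$. This automorphism exchanges the real places. By \eqref{eq:real} we get $\kappa(x)\in\rho^2\otimes\Pi$, and so $\kappa(x)$ vanishes on $S$.
\end{proof}

\begin{corollary}\label{cor:split}
Let $F$ be a perfect field with $\cd F\leq3$ over which $S$ has a point. Then there is a class $x\in\pi_{n,b}\sigma^\infty P^n$ of degree $1$ on the top cell.
\end{corollary}
\begin{proof}
By \eqref{eq:cells}, each cell $(p,q)$ of $P^{n-1}$ satisfies $p\leq n-1$ and $p-2q\leq n-1-2b$. Lemma \ref{lem:sphere}, applied with $(s,w)=(n-1-p,b-q)$, gives $\pi_{n-1,b}\Phi P^{n-1}=0$. By Lemma \ref{lem:torsion}, $\sigma^\infty P^{n-1}$ is $2$-complete. So $\pi_{n-1,b}\sigma^\infty P^{n-1}$ injects into $\pi_{n-1,b}LP^{n-1}$. Proposition \ref{prop:etalesplit} now shows that $\phi_{n-1}$ is stably null.
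\end{proof}

\section{The unstable Hopf invariant one problem}\label{sec:hopf}

In this section we prove Theorem \ref{thmx:main}. By \cite[\S\S6.3--6.4]{BCQ21}, condition (1) implies (2), condition (2) forces $S^{n,b}$ to be one of the eleven spheres in the table, and the first seven of these are $H$-spaces. We may therefore assume that $(n,b)$ is exceptional.

\subsection{Nonexistence}

\begin{proposition}
If a stable class of degree $(n,b)$ over $F$ has odd Hopf invariant, then $F$ satisfies the condition of Theorem \ref{thmx:main}.
\end{proposition}
\begin{proof}
The geometric realization of the class generates the classical $n$-stem, which is $2$-locally cyclic of order $2n+2$. It is Galois invariant for the action through $\chi^{-b}$. So $\chi^b\equiv1\pmod{2n+2}$. For odd $b$, this says that $\zeta_{2n+2}\in F$. For $b=2$, it says that $\chi\equiv\pm1\pmod 8$, that is, $\sqrt2\in F$.

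Let $b=2$. In the cofiber we have $\Sq^8\iota=\tau^2z$, and $\Sq^i\iota=0$ for $1\leq i\leq7$. The Adem relations give
\[
\Sq^2\Sq^8+\Sq^4\Sq^6=\Sq^8\Sq^2+\tau\Sq^9\Sq^1.
\]
Evaluating on $\iota$ yields $0=\Sq^2(\tau^2z)=\rho^2\tau z$. So $\rho^2=0$. This means that the quaternion algebra $(-1,-1)$ splits, and hence that $-1$ is a sum of two squares.
\end{proof}

This proves that (2) implies (3).

\subsection{Existence in cohomological dimension two}\label{ssec:cd2}

It remains to show that (3) implies (1). Put $F_0=\Q(\sqrt2)$. Let $Q$ be the projective conic $u_0^2+u_1^2+u_2^2=0$ over $F_0$, and let $F_1$ be its function field.

A field satisfying the condition for $S^{n,b}$ has a subfield which also satisfies it and is one of the following: a finite field, a totally imaginary number field, or (for $b=2$ only) the field $F_1$. By base change we may assume that $F$ is one of these. In the first two cases $\cd F\leq2$, and in the last $\cd F\leq3$.

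Put $E=T\wedge P^n\in\SH^{S^1}(F)$. This is $(b+1)$-effective. Corollary \ref{cor:split} provides a class
\[
x\in\pi_{n+2b,2b}\sigma^\infty E
\]
of degree $1$ on the top cell. If $o(x)=0$, then $x$ lifts to $E$. Composing the lift with $\lambda$ gives an $S^1$-stable map of odd Hopf invariant by \eqref{eq:KP}. Then $S^{n,b}$ is an $H$-space by Proposition \ref{prop:whitehead}.

The class $2x-\phi_n$ is torsion by Lemma \ref{lem:torsion}, and $o(\phi_n)=0$ since $\phi_n$ is a map of spaces. So $o(x)$ is torsion.

\begin{proposition}\label{prop:cd2}
If $\cd F\leq2$, then $o(x)=0$.
\end{proposition}
\begin{proof}
We have $2b=2(b+1)-2$. So $o(x)$ lies in a rational vector space by Proposition \ref{prop:desusp}.
\end{proof}

\subsection{The generic conic}

The one remaining case is $(n,b)=(7,2)$ and $F=F_1$, with $x\in\pi_{11,4}\sigma^\infty E$. We first identify the obstruction as a Galois cohomology class, and then show that this class is unramified.

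Work over $F_0$. The cells of weight $1$ in $P^7$ form a mod $2$ Moore spectrum. So the map to the first slice is a class $t\colon P^7\to\Sigma^{1,1}H$. Put $B=\Sigma^{5,3}H$. The class $t$ induces a map $\sigma^\infty E\to B$ with $4$-effective fiber. By \eqref{eq:ABH}, its adjoint $E\to\omega^\infty B$ also has $4$-effective fiber.

Let $D$ be the fiber of the counit $\sigma^\infty\omega^\infty B\to B$. The triangle identity gives $\omega^\infty D\simeq C(\omega^\infty B)$. Thus $D$ is $6$-effective by \eqref{eq:ABH}. It is killed by $2$ because $B$ is, and $rD=0$ by Lemma \ref{lem:counit}.

Let $(s,w)$ be $(11,4)$ or $(12,5)$. Over any extension of $F_0$ we have $\pi_{s,w}B=\pi_{s+1,w}B=0$. So the map $\sigma^\infty E\to\sigma^\infty\omega^\infty B$ sends a class $y\in\pi_{s,w}\sigma^\infty E$ to a class
\[
e(y)\in\pi_{s,w}D.
\]
This is the image of $o(y)$. Write $\eb(y)\in\pi_{s,w}(H\wedge D)$ for its Hurewicz image. The function $\eb$ is additive, vanishes on classes which lift to $E$, and commutes with the residue maps $\pi_{11,4}(F_1)\to\pi_{12,5}(K)$, where $K$ is the residue field of a closed point of $Q$.

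\begin{lemma}\label{lem:hasse}
If all residues of $\eb(x)$ vanish, then $o(x)=0$.
\end{lemma}
\begin{proof}
All homotopy groups in this proof are taken over $F_1$.

Apply Proposition \ref{prop:desusp} to the fiber of $E\to\omega^\infty B$, with $q=4$ and $d=3$. As $D$ is killed by $2$, this shows that the kernel of $\pi_{11,4}C(E)\to\pi_{11,4}D$ is torsion-free. So it suffices to show that $e(x)=0$.

The fiber of $D\to H\Z\wedge D$ is $7$-effective, killed by $2$, and has trivial realization. By Lemma \ref{lem:BL} its homotopy groups vanish in weight $4$. As $H\Z\wedge D$ is killed by $2$, its homotopy groups inject into those of $N=H\wedge D$. So it suffices to show that $\eb(x)=0$.

The mod $2$ motives of the Eilenberg--MacLane spaces $K(\F_2(3),p)$ with $p\geq6$ are sums of Tate motives \cite{Voe10}. Hence $H\wedge\sigma^\infty\omega^\infty B$ is a cellular $H$-module, and so is $N$. It follows that $s_6N$ is a sum of modules $\Sigma^{m,6}H$. We have $N=\Phi N$, and Lemma \ref{lem:BL} applied to $f_7N$ gives
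\[
\pi_{11,4}N\cong\pi_{11,4}\Phi(s_6N).
\]
By \eqref{eq:BL}, this group is a sum of copies of $H^3(F_1,\F_2)$. The identification is induced by maps of spectra over $F_0$, so it respects residues.

It remains to see that a class in $H^3(F_1,\F_2)$ with no residues on $Q$ is zero. By Kato's Hasse principle \cite[Theorem 0.8]{Kat86}, this may be checked over the function field of $Q$ over each completion $F_{0,\mathfrak{p}}$. At a real place, that function field has cohomological dimension $1$. At a finite place, $Q$ becomes $\PP^1$; at the place above $2$ this holds because the local degree is even. There an unramified class comes from $H^3(F_{0,\mathfrak{p}},\F_2)=0$.
\end{proof}

\begin{lemma}\label{lem:adem}
Let $K$ be the residue field of a closed point of $Q$. Then $\eb$ vanishes on the group $\pi_{12,5}\sigma^\infty E=\pi_{8,3}\sigma^\infty P^7$ over $K$.
\end{lemma}
\begin{proof}
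Note that $\cd K\leq2$ and that $\rho^2=0$ over $K$. The cohomology of $P^7$ is free over $\M$ on the cells \eqref{eq:cells}. Put $v=\Sq^1t\in H^{2,1}P^7$.

We claim that $v^4=0$. The class $v^2$ restricts to zero on $\Ub$, since $H^{4,2}(\Ub)=CH^2(\Ub)/2=0$. On $\RP^3$, with generator $a\in H^{1,0}$, the class $v$ restricts to $\Sq^1(\tau a)=\rho a+\tau a^2$. The square of this is $\rho^2a^2+\tau^2a^4=0$. So $v^2$ vanishes on both pieces of the pushout defining $P^7$, and its square is zero.

Now fix $y\in\pi_{8,3}\sigma^\infty P^7$. Let $Y$ be its cofiber, with top class $z\in H^{9,3}Y$. The restriction $H^{p,\ast}Y\to H^{p,\ast}P^7$ is surjective, and it is injective for $p\leq8$. Also $H^{p,\ast}Y=0$ for $p\geq12$. In particular $t$ and $v$ extend uniquely to $Y$.

By instability, $\Sq^8t$ is $0$ or $\tau^2z$, and this invariant is additive in $y$. By \S\ref{ssec:cd2}, there is an $S^1$-stable map $\alpha\colon S^{11,4}\to S^{4,2}$ of odd Hopf invariant over $K$. The composite
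\[
S^{12,5}\xrightarrow{\ \alpha\wedge\G_m\ }S^{4,2}\wedge\G_m\longrightarrow E,
\]
in which the second map includes the bottom cell, has invariant $\tau^2z$. It is $S^1$-stable, so $\eb$ vanishes on it. Subtracting it from $y$ if necessary, we may assume that $\Sq^8t=0$.

Let $V\subset H^{\ast,\ast}Y$ be the $\M$-span of $t$, $v$ and $\Sq^2v$. We claim that $V$ is closed under the Steenrod algebra. By the Cartan formula and the Adem relations, it suffices to apply the operations $\Sq^{2^i}$ to the three generators.

For $i\leq2$ the results lie in degrees at most $8$, so they may be computed in $P^7$. There $\Sq^2v=v^2$ and $\Sq^4v^2=v^4=0$. All the other values vanish, apart from $\Sq^1t=v$.

For $i=3$, we have $\Sq^8t=0$, and $\Sq^8\Sq^2v=0$ as it lies in degree $12$. The Adem relations give
\[
\Sq^8v=\Sq^8\Sq^1t=\Sq^2\Sq^7t+\Sq^1\Sq^8t+\rho\Sq^1\Sq^6v.
\]
This is zero, since $\Sq^7t$ and $\Sq^6v$ lie in degree $8$ and vanish on $P^7$. For $i\geq4$ the results vanish for degree reasons. This proves the claim.

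As $H_{8,3}P^7=0$, the top cell of $Y$ lifts to a homology class $\tilde z\in H_{9,3}Y$. It pairs trivially with the generators of $V$ for degree reasons. So it pairs trivially with every Steenrod operation on $t$. Hence $t_\ast\tilde z=0$ in $H_{9,3}(\Sigma^{1,1}H)=H_{13,5}B$.

Finally, $e(y)$ and $t$ fit into a map of cofiber sequences
\[
\bigl(S^{12,5}\to\sigma^\infty E\to\Sigma^{4,2}Y\bigr)\longrightarrow\bigl(D\to\sigma^\infty\omega^\infty B\to B\bigr).
\]
So $\eb(y)$ is the image of $t_\ast\tilde z$ under the boundary map $H_{13,5}B\to H_{12,5}D$, and is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmx:main}]
The residues of $\eb(x)$ are the values of $\eb$ on the residues of $x$. They vanish by Lemma \ref{lem:adem}, so $o(x)=0$ over $F_1$ by Lemma \ref{lem:hasse}. Together with Proposition \ref{prop:cd2}, this covers every field listed in \S\ref{ssec:cd2}.
\end{proof}

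\section{The $1$-line of the motivic Adams spectral sequence}\label{sec:1line}

We now apply Lemma \ref{lem:sphere} to the stable problem. It turns the question in Theorem \ref{thmx:kervaire} into one about a classical spectrum with cells in at most three consecutive dimensions.

\subsection{The Kervaire invariant}

We use the following classical fact \cite{Mil11}. If $\theta\in\pi_{2^a-2}S^0$ has order $2$ and is detected by $h_{a-1}^2$, then any lift of $\theta$ to $\pi_{2^a-1}(S^0/2)$ is detected by $h_a$ on the bottom cell.

\begin{proof}[Proof of Theorem \ref{thmx:kervaire}]
The class $\omega\tau^{2m}h_a$ has stem $s=2^a-1-d$ and weight $w=2^{a-1}-d-2m$. So $s-2w\geq d-1$. Put $Y=\Gamma(F,rS^{0,-w})$. As $\cd F$ is finite, the motivic Adams spectral sequence converges to the homotopy of the $2$-complete sphere \cite{HKO11}. Lemma \ref{lem:sphere}, applied in stems $s$ and $s-1$, identifies the group in degree $(s,w)$ with $\pi_sY$.

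The spectrum $Y$ is $(-d)$-connective, and $H_{-i}(Y;\F_2)=H^i(F,\F_2)$. Since $rH$ is constant, realization maps the motivic Adams spectral sequence in weight $w$ to the classical one for $Y$. In stem $s$ both have zero $0$-line. Among the stems $s,\dots,s+d$, only the last contains a class $h_i$. So both $1$-lines in stem $s$ are $H^d(F,\F_2)\cdot h_a$, and the map between them is the identity. Thus $\omega\tau^{2m}h_a$ is a permanent cycle if and only if $\omega h_a$ is one for $Y$.

The Bockstein $H_{1-d}Y\to H_{-d}Y$ is multiplication by $(d-1+w)\rho=\rho$. So $\omega$ is the image of the bottom cell under some map $\Sigma^{-d}S^0/2\to Y$. With the classical fact above, this proves the first claim of (1).

Conversely, suppose that $\omega h_a$ is a permanent cycle. Let $W$ be the $d$-skeleton of $H\F_2$. This is $S^0\cup_2e^1$ for $d=1$, and $S^0\cup_2e^1\cup_\eta e^2$ for $d=2$. Choose a map $Y\to\Sigma^{-d}H\F_2$ which is nonzero on $\omega$. As $Y$ has no mod $2$ cohomology in positive degrees, this map lifts to $\Sigma^{-d}W^\wedge_2$. We obtain a class $\beta\in\pi_{2^a-1}W^\wedge_2$ detected by $h_a$ on the bottom cell.

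Let $\theta\in\pi_{2^a-2}S^0$ be the component on $S^1$ of the image of $\beta$ in $W/S^0$, which is $S^1$ or $S^1\vee S^2$. Suppose that $\theta$ is not detected by $h_{a-1}^2$. This is the only nonzero class of filtration at most $2$ in stems $2^a-2$ and $2^a-3$. So the image of $\beta$ in $W/S^0$ has Adams filtration at least $3$.

Let $A_k$ be the quotient of $S^0$ by the $k$th stage of its Adams tower. The image of $\beta$ in $W\wedge A_3$ then comes from a class in $\pi_{2^a-1}A_3$. That class is nonzero in $A_2$, since $\beta$ has filtration $1$. This says that $d_2(h_a)=0$, contrary to Adams' differential. So $\theta$ has Kervaire invariant one, proving (2). If $d=1$, then $2\theta=0$ because $\theta$ lifts to $S^0/2$. This completes (1).

Elements of Kervaire invariant one and order $2$ exist in stems $14$, $30$ and $62$; see \cite{Xu16} for the last. There are no elements of Kervaire invariant one in stem $2^a-2$ for $a\geq8$ \cite{HHR16}.
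\end{proof}

\subsection{Local fields and the rational numbers}

\begin{corollary}
Let $p\equiv3\pmod4$ be prime, and let $m\geq0$. The following classes are permanent cycles for $4\leq a\leq6$, and are not for $a\geq8$:
\begin{enumerate}
\item $\rho^2\tau^{2m}h_a$ over $\Q_2$;
\item $\{-1,p\}\tau^{2m}h_a$ over $\Q_p$ and over $\Q$.
\end{enumerate}
\end{corollary}
\begin{proof}
The local cases are instances of Theorem \ref{thmx:kervaire} with $d=2$. Over $\Q$, the negative statement follows by restriction to $\Q_p$. For the positive statement, apply Theorem \ref{thmx:kervaire} to the symbol $\{-1,\sqrt{-p}\}$ over $\Q(\sqrt{-p})$. The transfer to $\Q$ is a map of Adams spectral sequences, and it sends this symbol to $\{-1,p\}$.
\end{proof}

\end{document}
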